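\documentclass[11pt, oneside, reqno]{amsart}
\usepackage{amssymb}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Sharp Partial Regularity for Hele-Shaw Flow]{Sharp Partial Regularity for the Hele-Shaw Problem with Point Injection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Hele-Shaw flow from a point source in $\R^n$, starting from a star-shaped domain whose logarithmic radius is $L$-Lipschitz. The interface equation has exactly one global strong solution, its slope decays at the optimal rate, and at positive times the interface is analytic outside a closed set. In the plane this set is empty if $L\le1$ and has dimension at most $2-\pi/(2\arctan L)$ if $L>1$. The bound is attained for every $L>1$. The planar codimension is wrong for large $L$ when $n\ge3$: the optimal codimension is comparable to $L^{-2}$, with absolute constants if $n\geq 4$ and up to a logarithm if $n=3$.
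\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the one-phase Hele-Shaw flow generated by a point source. A viscous fluid fills a region $\Omega(t)\subset\R^n$, $n\ge2$, and more fluid enters through the origin at a constant rate. The pressure $p$ and the normal velocity $V$ of the interface satisfy
\begin{equation}\label{eq:HS}
-\Delta p=|\Sp|\,\delta\ \text{ in }\Omega(t),\qquad p=0\ \text{ and }\ V=|\nabla p|\ \text{ on }\partial\Omega(t),
\end{equation}
where $\Sp$ is the unit sphere. The flow rounds off an obtuse corner at once, while an acute corner survives for a while. We ask how large a part of a general Lipschitz interface can remain singular.

\subsection{Main results}
We work with star-shaped domains
\[
\Omega_\eta:=\{r\omega:\ \omega\in\Sp,\ 0\le r<e^{\eta(\omega)}\}.
\]
Let $\cP[\eta]$ be the flux of $-\nabla p$ through $\partial\Omega_\eta$ per unit solid angle, defined in \eqref{eq:P}. For $\Omega(t)=\Omega_{\eta(\cdot,t)}$, problem \eqref{eq:HS} becomes
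\begin{equation}\label{eq:interface}
\partial_t\eta=e^{-n\eta}\,\cP[\eta],\qquad \eta(\cdot,0)=\eta_0 .
\end{equation}
A \emph{strong solution} is a function
\[
\eta\in C(\Sp\times[0,\infty))\cap L^\infty_{\rm loc}([0,\infty);W^{1,\infty}(\Sp)),\qquad \partial_t\eta\in L^\infty_{\rm loc}([0,\infty);L^2(\Sp)),
\]
which takes the initial value and satisfies the equation for almost every $t$.

For $n=2$ one has $\cP[\eta]=1-G(e^\eta)\eta$, with $G$ the Dirichlet-to-Neumann operator, so \eqref{eq:interface} is the equation of Liang \cite{Liang}. Theorem~1.1 of \cite{Liang} gives a planar strong solution for each Lipschitz $\eta_0$, with radial bounds and with $\|\nabla\eta(\cdot,t)\|_{L^\infty}\le\|\nabla\eta_0\|_{L^\infty}$. Our main theorem contains that result and describes the regularity of the solution. It is stated in terms of the closed \emph{waiting sets}
\[
W(t):=\{\omega\in\Sp:\ \eta(\omega,t)=\eta_0(\omega)\},\qquad t>0 .
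\]

\begin{theorem}[Main theorem]\label{thm:main}
Let $n\ge2$, $L>0$, and let $\eta_0\in W^{1,\infty}(\Sp)$ satisfy $\|\nabla\eta_0\|_{L^\infty}\le L$. Put $r_0=\min e^{\eta_0}$ and $R_0=\max e^{\eta_0}$. Then \eqref{eq:interface} has exactly one strong solution, and the following hold.
\begin{enumerate}
\item We have $r_0^n+nt\le e^{n\eta}\le R_0^n+nt$. Almost everywhere, $\partial_t\eta\ge0$ and
\begin{equation}\label{eq:harnack}
|\nabla\eta|+nLt\,\partial_t\eta\le L .
\end{equation}
Moreover $\|\nabla\eta(\cdot,t)\|_{L^\infty}\le C_nL\,(1+t/R_0^n)^{-1-1/n}$.
\item For $t>0$, the function $\eta(\cdot,t)$ is real analytic on $\Sp\setminus W(t)$. On the open set $\{(\omega,t):t>0,\ \omega\notin W(t)\}$ the solution is $C^1$ and satisfies \eqref{eq:interface} pointwise.
\item If $L\le(n-1)^{-1/2}$, then $W(t)$ is empty for every $t>0$.
\item If $n=2$ and $L>1$, then for every $t>0$ the upper Minkowski dimension of $W(t)$ is at most
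\[
d(L):=2-\frac{\pi}{2\arctan L},
\]
and the Hausdorff measure $\cH^{d(L)}(W(t))$ is zero.
\item If $n\ge3$ and $L>(n-1)^{-1/2}$, then for every $t>0$ the upper Minkowski dimension of $W(t)$ is at most $n-1-\dfrac1{10L^2}$.
\end{enumerate}
\end{theorem}

The decay rate in (1) is attained whenever the centroid of $\Omega_{\eta_0}$ is not the origin; see Proposition~\ref{prop:decay}. The next theorem shows that (3) and (4) are optimal, and that (5) has the right order when $n\ge4$. Here $\dim$ denotes Hausdorff dimension.

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $n\ge2$ and $L>(n-1)^{-1/2}$. There are $\eta_0$ with $\|\nabla\eta_0\|_{L^\infty}\le L$, a time $T>0$, and a nonempty compact set $E\subset W(T)$ such that, for $0\le t<T$, the function $\eta(\cdot,t)$ is differentiable at no point of $E$, and
\[
\begin{cases}
\dim E=d(L)&\text{if }n=2,\\
\dim E\ge 2-CL^{-2}\log(2+L)&\text{if }n=3,\\
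\dim E\ge n-1-CL^{-2}&\text{if }n\ge4.
\end{cases}
\]
The constant $C$ is absolute.
\end{theorem}

The planar codimension $1-d(L)$ is asymptotic to $2/(\pi L)$ as $L\to\infty$. Thus steep interfaces in dimension $n\ge3$ can carry much larger singular sets than products of planar examples do. For $n\geq 3$ we do not find the exact optimal dimension, and for $n=3$ our two bounds on the codimension differ by a logarithm.

\subsection{Relationship with previous work}
The closest work is \cite{Liang}, which adapts the method of Dong--Gancedo--Nguyen \cite{DGN} for the Muskat problem. There the dimension is two, uniqueness is obtained among viscosity solutions, and smoothing is obtained for small slopes and short times from Choi--Jerison--Kim \cite{CJK}. By our uniqueness statement, Theorem~\ref{thm:main} applies to the solution constructed in \cite{Liang}.

Parts (1)--(3) rest on established methods. The obstacle formulation is that of Elliott--Janovsk\'y \cite{EJ} and Gustafsson \cite{Gus}; see DiBenedetto--Friedman \cite{DF} for star-shaped configurations. Alazard--Koch \cite{AK} used it to study well-posedness, eventual analyticity and waiting times for the gravity-driven problem in all dimensions. Gustafsson--Prokhorov--Vasil'ev \cite{GPV} proved global existence for analytic starlike planar domains. Decay rates governed by Richardson's moments \cite{Ric} were found by Vondenhoff \cite{Von} near balls and by Lin \cite{Lin} near polynomial solutions.

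Waiting at an individual point has been studied by King--Lacey--V\'azquez \cite{KLV} and Sakai \cite{Sak} for corners, and by Choi--Kim \cite{CK} in terms of the growth of the initial pressure. The critical role of quadratic growth comes from these works. In particular, the number $(n-1)^{-1/2}$ is the slope of the familiar cone that carries a quadratic harmonic function. Collins--Kim--Munoz \cite{CKM} recently analyzed singularities of a different kind, created by collisions and by closing holes.

Our main contribution is the size of the waiting set, namely parts (4) and (5) and Theorem~\ref{thm:sharp}. We know of no earlier result of this type. Vanishing of the initial velocity would not give such a bound: Gallegos \cite{Gal} constructed planar Lipschitz domains whose Green function has vanishing derivative on a boundary set of dimension one.

\subsection{New challenges and main ideas}
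At a waiting point the initial pressure vanishes faster than quadratically. To count such points we study the positive harmonic function $w=-x\cdot\nabla p$ on the level sets of $p$. In the plane we apply Kolmogorov's weak-type argument to a power of a holomorphic function with values in a sector. This is a classical device for Lipschitz domains; compare \cite{Ken}. In higher dimensions we combine Hardy's inequality along rays with a square-function identity, in the spirit of \cite{DJK}, for a negative power of $w$. The exponent that results does not depend on $n$.

For the examples, a cutoff argument turns quadratic decay of the pressure in one domain into waiting for a slightly smaller domain. The planar examples are built from Cantor measures, and are concatenated as in \cite{Gal} to reach the endpoint. When $n\ge3$, thin spikes of air can screen the pressure while occupying little area. We place such spikes at every scale and use periodic correctors, as in the homogenization of perforated domains \cite{CM}.

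\subsection{Outline of the paper}
\begin{enumerate}
\item Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:green} contains the estimates for the pressure.
\item Section~\ref{sec:gwp} proves existence, uniqueness and parts (1)--(2) of Theorem~\ref{thm:main}.
\item Section~\ref{sec:waiting} proves parts (3)--(5), and Section~\ref{sec:examples} proves Theorem~\ref{thm:sharp}.
\item Appendix~\ref{app} states the classical results (A1)--(A5) that we quote.
\end{enumerate}

\section{Notations and Conventions}\label{sec:notation}
Distances on $\Sp$ are geodesic, and $N_\lambda(E)$ is the open $\lambda$-neighborhood of $E\subset\Sp$. We write $\nu$ for the outer unit normal and $\one_D$ for an indicator function. The notation $f\simeq g$ means that $f/g$ is bounded above and below by positive constants. We let $\cN(x)=-\log|x|$ if $n=2$ and $\cN(x)=|x|^{2-n}/(n-2)$ if $n\ge3$, so that $-\Delta\cN=|\Sp|\delta$.

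A \emph{rotation by $\theta\ge0$} is a rotation $O$ through the angle $\theta$ in a two-dimensional subspace. It moves each point of $\Sp$ by at most $\theta$. If $\eta$ is $L$-Lipschitz, then $\Omega_\eta$ is a Lipschitz domain and
\begin{equation}\label{eq:inclusion}
\Omega_\eta\subset\lambda O\,\Omega_\eta\qquad\text{for }\lambda\ge e^{L\theta}.
\end{equation}
On $\partial\Omega_\eta$ we have $\nu\,dS=e^{(n-1)\eta}(\omega-\nabla\eta)\,d\omega$.

The \emph{pressure} of $\Omega_\eta$ is the solution of $-\Delta p=|\Sp|\delta$ in $\Omega_\eta$ with zero boundary values, extended by zero. We define $\cP[\eta]\ge0$ by
\begin{equation}\label{eq:P}
\int_{\R^n}p\,\Delta\varphi\,dx=\int_\Sp\varphi(e^\eta\omega)\,\cP[\eta]\,d\omega-|\Sp|\varphi(0),\qquad\varphi\in C^\infty(\R^n).
\end{equation}
Thus $\cP[\eta]\,d\omega/|\Sp|$ is the radial projection of harmonic measure at the origin, and $\cP[\eta]\in L^2(\Sp)$ by (A1). If $n=2$, then $\phi=p+\log|x|$ is the harmonic extension of $\eta$, and \eqref{eq:P} gives
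\[
\int_{\Omega_\eta}\nabla\phi\cdot\nabla\varphi\,dx=\int_\Sp\varphi(e^\eta\omega)\,(1-\cP[\eta])\,d\omega .
\]
This is the identity $G(e^\eta)\eta=1-\cP[\eta]$ used in the introduction.

\section{The Pressure of a Star-Shaped Domain}\label{sec:green}
In this section $\eta$ is a fixed $L$-Lipschitz function, $h=e^\eta$, and $p$ is the pressure of $\Omega=\Omega_\eta$. Constants may depend on $\Omega$ and $L$. For $A,\rho>0$ consider the closed set
\[
E_{A,\rho}:=\bigl\{\omega\in\Sp:\ p(x)\le A|x-h(\omega)\omega|^2\ \text{ whenever }|x-h(\omega)\omega|\le\rho\bigr\}.
\]
Our aim is the following bound.

\begin{proposition}[Points of quadratic vanishing]\label{prop:count}
For all sufficiently small $\lambda>0$, depending on $A$ and $\rho$,
\begin{equation}\label{eq:count_n}
|N_\lambda(E_{A,\rho})|\le C_A\,\lambda^{1/(10L^2)} .
\end{equation}
If $n=2$ and $m:=\pi/(2\arctan L)$, then also
\begin{equation}\label{eq:count_2}
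|N_\lambda(E_{A,\rho})|\le C\,(A\lambda)^{m-1},
\end{equation}
with $C$ independent of $A$ and $\rho$.
\end{proposition}

\subsection{Level-set coordinates}
Let $w:=-x\cdot\nabla p$, and let $\nabla_\omega p$ be the gradient of $p(r\omega)$ in $\omega$. By \eqref{eq:inclusion} and the maximum principle,
\[
p(x)\le\lambda^{2-n}p(O^{-1}x/\lambda)\le p(O^{-1}x/\lambda),\qquad\lambda=e^{L\theta}.
\]
Differentiating at $\theta=0$ gives
\begin{equation}\label{eq:cone}
|\nabla_\omega p|\le Lw\qquad\text{in }\Omega\setminus\{0\}.
\end{equation}
The function $w$ is harmonic and nonnegative in $\Omega\setminus\{0\}$, and positive near the origin. Hence it is positive in $\Omega\setminus\{0\}$.

Each level set $\{p=s\}$, $s>0$, is therefore a smooth radial graph $|x|=r(\omega,s)$, and $r(\cdot,s)\to h$ uniformly as $s\to0$. We use $(\omega,s)$ as coordinates in $\Omega\setminus\{0\}$. With $\Theta:=1+|\nabla_\omega p|^2/w^2\in[1,1+L^2]$, we have
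\begin{equation}\label{eq:coords}
dx=\frac{r^n}{w}\,d\omega\,ds,\qquad|\nabla p|^2=\frac{w^2\Theta}{r^2},\qquad\partial_r=-\frac wr\,\partial_s .
\end{equation}
By the coarea formula, $|\nabla p|\,dS=r^{n-2}w\,\Theta\,d\omega$ on each level set.

\subsection{Integrability of $1/w$}
\begin{lemma}[Weak-type bound in the plane]\label{lem:weak}
If $n=2$, then $|\{\omega:w(\omega,s)\le\lambda\}|\le C\lambda^{m-1}$ for all $s,\lambda>0$, where $C$ depends only on $L$.
\end{lemma}

\begin{proof}
The function $\Phi=-2z\,\partial_zp$ is holomorphic in $\Omega$, with $\Phi(0)=1$, $\re\Phi=w$ and $|\im\Phi|=|\nabla_\omega p|$. By \eqref{eq:cone}, $|\arg\Phi|\le\arctan L$, so $\re\Phi^m\ge0$. For $\eps>0$, the harmonic function $\re\frac{\eps}{\eps+\Phi^m}$ is nonnegative, is at most $\eps$ at the origin, and is at least $\frac12$ where $|\Phi|^m\le\eps$.

Integrate it against the harmonic measure $\frac1{2\pi}w\Theta\,d\omega$ of $\{p>s\}$ at the origin. The choice $\eps=(1+L^2)^{m/2}\lambda^m$ gives
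\[
\int_{\{w(\cdot,s)\le\lambda\}}w\,d\omega\le4\pi(1+L^2)^{m/2}\lambda^m .
\]
Hence $|\{\lambda/2<w(\cdot,s)\le\lambda\}|\le C\lambda^{m-1}$. Since $m>1$, we may sum this over $\lambda,\lambda/2,\lambda/4,\dots$.
\end{proof}

\begin{lemma}[A weighted bound in all dimensions]\label{lem:hardy}
Let $q=1/(2L^2)$ and $\beta=1/(5L^2)$. For some $s_0>0$,
\[
\int_0^{s_0}\!\!\int_\Sp s^{\beta-1}w^{-q}\,d\omega\,ds<\infty .
\]
\end{lemma}

\begin{proof}
We have
\[
\frac{(q+1)(q+2)}{q^2}=1+6L^2+8L^4,\qquad\frac{\beta+1}{\beta}(1+L^2)=1+6L^2+5L^4 .
\]
So there is $\vartheta\in(0,1)$ with
\begin{equation}\label{eq:gain}
\vartheta\,\frac{(q+1)(q+2)}{q^2}\,\beta^2>\beta(\beta+1)(1+L^2).
\end{equation}
Choose $s_0$ so that $\vartheta h^{n-2}\le r^{n-2}\le h^{n-2}$ for $s\le s_0$. For $0<\eps<s_0$ put $\psi(s)=(s-\eps)^{\beta+1}$, $Y=w^{-q/2}$, and
\[
I_\eps:=\int_\eps^{s_0}\!\!\int_\Sp(s-\eps)^{\beta-1}Y^2h^{n-2}\,d\omega\,ds<\infty .
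\]
Below, $C$ is independent of $\eps$. Apply Green's identity to $\psi(p)$ and $w^{-q-1}$ in $\{\eps<p<s_0\}$. There are no boundary terms on $\{p=\eps\}$, because $\psi(\eps)=\psi'(\eps)=0$. Since $p$ and $w$ are harmonic, we get
\[
(q+1)(q+2)\int\psi(p)\,w^{-q-3}|\nabla w|^2\,dx\le\int\psi''(p)\,w^{-q-1}|\nabla p|^2\,dx+C .
\]
On the left use $|\nabla w|\ge|\partial_rw|$. Then \eqref{eq:coords} and $w^{-q-2}(\partial_sw)^2=4q^{-2}(\partial_sY)^2$ yield
\begin{equation}\label{eq:energy}
\frac{4\vartheta(q+1)(q+2)}{q^2}\int_\eps^{s_0}\!\!\int_\Sp(s-\eps)^{\beta+1}(\partial_sY)^2h^{n-2}\,d\omega\,ds\le\beta(\beta+1)(1+L^2)I_\eps+C .
\end{equation}
For fixed $\omega$, expand the inequality $\int_\eps^{s_0}(s-\eps)^{\beta-1}\bigl((s-\eps)\partial_sY+\frac\beta2Y\bigr)^2ds\ge0$ and integrate the cross term by parts. This gives Hardy's inequality
\[
\frac{\beta^2}4\int_\eps^{s_0}(s-\eps)^{\beta-1}Y^2\,ds\le\int_\eps^{s_0}(s-\eps)^{\beta+1}(\partial_sY)^2\,ds+\frac\beta2s_0^\beta\,Y(\omega,s_0)^2 .
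\]
Inserting it in \eqref{eq:energy} and using \eqref{eq:gain}, we find $I_\eps\le C$. Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Let $\omega\in N_\lambda(E_{A,\rho})$, with $\lambda$ small. The point $(h(\omega)-\lambda)\omega$ lies within $C\lambda$ of $h(\omega_0)\omega_0$ for some $\omega_0\in E_{A,\rho}$. The pressure there is thus at most $s_\lambda:=C^2A\lambda^2$.

For $s\in[s_\lambda,2s_\lambda]$ it follows that $r(\omega,s)\le h(\omega)-\lambda$, and $r(\omega,s)$ is close to $h(\omega)$. So $p$ is positive and harmonic in a ball of radius $c\lambda$ about $r(\omega,s)\omega$. The gradient estimate gives
\[
w(\omega,s)\le Cs/\lambda\le CA\lambda\qquad\text{for }\omega\in N_\lambda(E_{A,\rho}),\ s\in[s_\lambda,2s_\lambda].
\]
Now \eqref{eq:count_2} follows from Lemma~\ref{lem:weak}. Lemma~\ref{lem:hardy} gives $|N_\lambda(E_{A,\rho})|\,\lambda^{2\beta-q}\le C_A$. This is \eqref{eq:count_n}, since $q-2\beta=1/(10L^2)$.
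\end{proof}

\section{Global Well-Posedness of the Interface Equation}\label{sec:gwp}
Write $\Omega_0=\Omega_{\eta_0}$. By (A3), for each $t>0$ there is a compactly supported $u^t\ge0$, positive in $\Omega_0$, such that $u^t-t\cN\in C^1(\R^n)$ and
\begin{equation}\label{eq:obstacle}
\Delta u^t=\one_{\{u^t>0\}}-\one_{\Omega_0}-|\Sp|\,t\,\delta .
\end{equation}
We set $u^0=0$. The next lemma shows in particular that $u^t$ is unique, and increasing in $t$ and in $\Omega_0$.

\begin{lemma}[Comparison principle]\label{lem:comparison}
Let $t'\ge t$ and $v\ge0$. If $v-t'\cN$ is continuous and $\Delta(v-t'\cN)\le1-\one_{\Omega_0}$ in $\R^n$, then $u^t\le v$.
\end{lemma}

\begin{proof}
The difference $u^t-v$ extends to a continuous function from $\R^n$ to $[-\infty,\infty)$. On the bounded open set where it is positive we have $u^t>0$, so it is subharmonic there. By the maximum principle that set is empty.
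\end{proof}

\subsection{Uniqueness}
Let $\eta$ be a strong solution, with domains $\Omega(t)$ and pressures $p^t$. As $\cP\ge0$, the domains increase. The chain rule gives
\begin{equation}\label{eq:transport}
\int_{\Omega(t)}\varphi\,dx-\int_{\Omega_0}\varphi\,dx=\int_0^t\!\!\int_\Sp\varphi(e^\eta\omega)\,e^{n\eta}\,\partial_s\eta\,d\omega\,ds .
\end{equation}
By \eqref{eq:interface} and \eqref{eq:P}, the function $v=\int_0^tp^s\,ds$ satisfies $\Delta v=\one_{\Omega(t)}-\one_{\Omega_0}-|\Sp|t\delta$. Also $v-t\cN$ is continuous, and $\{v>0\}=\Omega(t)$ because $\eta$ is continuous in time. Hence $v=u^t$. So $\Omega(t)=\{u^t>0\}$ is determined by $\eta_0$.

\subsection{Existence}
Now define $\Omega(0):=\Omega_0$ and $\Omega(t):=\{u^t>0\}$ for $t>0$. Let $O$ be a rotation by $\theta$, and let $\lambda\ge e^{L\theta}$. The function $\lambda^2u^t(O^{-1}x/\lambda)$ solves \eqref{eq:obstacle} for the domain $\lambda O\Omega_0$ and the time $\lambda^nt$. By \eqref{eq:inclusion} and Lemma~\ref{lem:comparison},
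\begin{equation}\label{eq:nested}
\Omega(t')\subset\lambda O\,\Omega(t)\qquad\text{for }0<t'\le\lambda^nt .
\end{equation}
The case $O=I$, $t'=t$ shows that $\Omega(t)=\Omega_{\eta(\cdot,t)}$ for some function $\eta\ge\eta_0$. The general case then gives
\begin{equation}\label{eq:twopoint}
\eta(\omega',t')\le\eta(\omega,t)+\max\Bigl\{L\dist(\omega,\omega'),\ \frac1n\log\frac{t'}t\Bigr\},\qquad t,t'>0 .
\end{equation}
So $\eta$ is $L$-Lipschitz in $\omega$, and nondecreasing and locally Lipschitz in $t>0$. At a point of differentiability, take $\omega'$ at distance $\theta$ from $\omega$ in the direction of $\nabla\eta$, take $t'=e^{nL\theta}t$, and let $\theta\to0$. This proves \eqref{eq:harnack}.

Integrating \eqref{eq:obstacle} gives $|\Omega(t)|=|\Omega_0|+|\Sp|t$. Together with the Lipschitz bound, this shows that $\eta(\cdot,t)\to\eta_0$ uniformly as $t\to0$. In particular \eqref{eq:transport} holds.

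Let $p^t$ be the pressure of $\Omega(t)$. For $0\le t<t'$, the nonnegative function $u^{t'}-u^t$ has Laplacian $\one_{\Omega(t')\setminus\Omega(t)}-|\Sp|(t'-t)\delta$. The maximum principle in $\Omega(t)$ and in $\Omega(t')$ gives
\begin{equation}\label{eq:sandwich}
(t'-t)\,p^t\le u^{t'}-u^t\le(t'-t)\,p^{t'} .
\end{equation}
As $p^t$ is monotone in $t$, summing over fine partitions yields $u^t=\int_0^tp^s\,ds$. Test \eqref{eq:obstacle} with $\varphi$ and use \eqref{eq:P} and \eqref{eq:transport}:
\[
\int_0^t\!\!\int_\Sp\varphi(e^\eta\omega)\bigl(e^{n\eta}\partial_s\eta-\cP[\eta]\bigr)\,d\omega\,ds=0 .
\]
Differentiating in $t$, for a countable dense family of $\varphi$, gives \eqref{eq:interface} for almost every $t$. By (A1), $\partial_t\eta\in L^\infty_{\rm loc}([0,\infty);L^2)$. Thus $\eta$ is a strong solution.

For a centered ball $\cP=1$, so $e^{n\eta}=R^n+nt$ is the solution starting from $B_R$. Since $B_{r_0}\subset\Omega_0\subset B_{R_0}$, comparison gives the radial bounds in Theorem~\ref{thm:main}(1).

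\subsection{Regularity outside the waiting set}
Let $t_0>0$ and $\omega_0\notin W(t_0)$. In a fixed ball about $e^{\eta(\omega_0,t_0)}\omega_0$ we have $\Delta u^t=\one_{\{u^t>0\}}$. By \eqref{eq:twopoint}, for $t$ near $t_0$ the set $\{u^t=0\}$ contains a truncated cone of fixed size at each free boundary point. So (A4) applies. The interface is analytic near our point, and its $C^{1,\gamma}$ bounds are uniform in $t$ near $t_0$. It is transversal to the rays because $|\nabla\eta|\le L$. Hence $\eta(\cdot,t)$ is analytic near $\omega_0$.

For $t<t'$ and $\lambda=(t'/t)^{1/n}$, \eqref{eq:nested} gives $p^t\le p^{t'}\le p^t(\cdot/\lambda)$. So $p^t(x)$ is jointly continuous for $t>0$, $x\ne0$. Boundary Schauder estimates bound $p^t$ in $C^{1,\gamma}$ up to the interface near our point, uniformly in $t$. By compactness, $\nabla\eta$ and
\[
\cP[\eta]=-e^{(n-1)\eta}(\omega-\nabla\eta)\cdot\nabla p^t(e^\eta\omega)
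\]
are jointly continuous near $(\omega_0,t_0)$. By \eqref{eq:interface}, so is $\partial_t\eta$. This proves Theorem~\ref{thm:main}(2).

\subsection{Decay of the slope}
The case $k=1$ of the next result, in which the hypothesis is empty, completes the proof of Theorem~\ref{thm:main}(1).

\begin{proposition}[Large-time asymptotics]\label{prop:decay}
Let $k\ge1$. Suppose that $\int_{\Omega_0}H=0$ for all homogeneous harmonic polynomials $H$ of degrees $1,\dots,k-1$. Then
\[
\|\nabla\eta(\cdot,t)\|_{L^\infty}\le C_{n,k}L\,(1+t/R_0^n)^{-1-k/n}.
\]
If $\int_{\Omega_0}H\ne0$ for a homogeneous harmonic polynomial $H$ of degree $k$, then $\|\nabla\eta(\cdot,t)\|_{L^\infty}\ge c\,t^{-1-k/n}$ for some $c>0$ and all $t\ge1$.
\end{proposition}

\begin{proof}
By scaling let $R_0=1$. In view of \eqref{eq:twopoint}, for the upper bound we may assume $R:=(nt)^{1/n}\ge4$. Then $\overline{B_R}\subset\Omega(t)$ and $W(t)=\emptyset$. Let $A$ be an antisymmetric matrix of operator norm at most one, and put
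\[
v=Ax\cdot\nabla u^t,\qquad g=2u^t-x\cdot\nabla u^t .
\]
Both functions vanish on $\partial\Omega(t)$. In $\Omega(t)$, equation \eqref{eq:obstacle} gives
\[
-\Delta v=\mu:=Ax\cdot\nabla\one_{\Omega_0},\qquad-\Delta g=nt|\Sp|\delta-x\cdot\nabla\one_{\Omega_0}\ge nt|\Sp|\delta .
\]
Hence $g\ge R^np^t$. The measure $\mu$ is supported in $\overline{B_1}$ and has total variation at most $L|\Sp|$. It annihilates harmonic polynomials of degree less than $k$. Indeed $\int H\,d\mu=-\int_{\Omega_0}Ax\cdot\nabla H$, and the operator $Ax\cdot\nabla$ kills constants and preserves the homogeneous harmonic polynomials of each degree.

Let $\mathcal G$ be the Green function of $\Omega(t)$, and let $x\in\Omega(t)\setminus B_R$. Then $\mathcal G(x,\cdot)$ is positive and harmonic in $B_R$. On $\overline{B_1}$ it therefore differs from its Taylor polynomial of degree $k-1$ at the origin by at most $CR^{-k}\mathcal G(x,0)$. Consequently
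\[
|v(x)|=\Bigl|\int\mathcal G(x,y)\,d\mu(y)\Bigr|\le CLR^{-k}p^t(x)\le CLR^{-k-n}g(x).
\]
On $\partial\Omega(t)$ we have $D^2u^t=\nu\otimes\nu$ from inside. Taking normal derivatives gives $|Ax\cdot\nu|\le CLR^{-k-n}\,x\cdot\nu$. This says that $|A\omega\cdot\nabla\eta|\le CLR^{-k-n}$, and $A$ was arbitrary.

For the lower bound, test \eqref{eq:obstacle} with $H$ and use $\int_\Sp H\,d\omega=0$. For $t\ge1$,
\[
\Bigl|\int_{\Omega_0}H\Bigr|=\Bigl|\int_{\Omega(t)}H\Bigr|=\frac1{n+k}\Bigl|\int_\Sp H\,e^{(n+k)\eta}\,d\omega\Bigr|\le Ct^{1+k/n}\|\nabla\eta(\cdot,t)\|_{L^\infty}.\qedhere
\]
\end{proof}

\section{The Size of the Waiting Set}\label{sec:waiting}
\subsection{The pressure at a waiting point}
\begin{lemma}\label{lem:waiting}
Let $\omega_0\in W(T)$ and $x_0=e^{\eta_0(\omega_0)}\omega_0$.
\begin{enumerate}
\item For $0\le t<T$ and $|x-x_0|\le r_0/2$ we have $(T-t)\,p^t(x)\le u^T(x)\le C_n|x-x_0|^2$.
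\item For $0\le t<T$, the function $\eta(\cdot,t)$ is not differentiable at $\omega_0$.
\item We have $p^0(x)=o(|x-x_0|^2)$ as $x\to x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first inequality follows from \eqref{eq:sandwich}. In $B_{r_0}(x_0)$ we have $u^T\ge0$ and $0\le\Delta u^T\le1$, and $u^T(x_0)=0$. Harnack's inequality in $B_{2|x-x_0|}(x_0)$ gives the second.

(2) Otherwise $\Omega(t)$ contains truncated circular cones with vertex $x_0$ that are arbitrarily close to a half-space. One of these cones carries a positive harmonic function, homogeneous of degree less than two, which vanishes on its sides. By the maximum principle $p^t$ dominates a multiple of this function near $x_0$. This contradicts (1).

(3) Suppose that $p^0(x_j)\ge c\rho_j^2$, where $c>0$ and $0<\rho_j=|x_j-x_0|\to0$. By (1),
\[
\Lambda:=\sup\{\lambda:\ u^T\ge\lambda p^0\text{ in some neighborhood of }x_0\}
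\]
belongs to $[T,\infty)$. Rotate so that $\Omega_0$ is a Lipschitz epigraph near $x_0$, and put
\[
u_j(x)=\rho_j^{-2}u^T(x_0+\rho_jx),\qquad p_j(x)=\rho_j^{-2}p^0(x_0+\rho_jx),\qquad D_j=\rho_j^{-1}(\Omega_0-x_0).
\]
By (1) these functions are locally uniformly bounded. Along a subsequence, $D_j$ converges locally to a Lipschitz epigraph $D$, and $u_j\to u_\infty\geq0$ in $C^1_{\rm loc}(\R^n)$. By boundary H\"older estimates we may also assume that $p_j\to p_\infty$ locally uniformly. Both limits are harmonic in $D$, and $u_\infty\ge\Lambda p_\infty$. The function $p_\infty$ vanishes outside $D$ and is not identically zero, so it is positive in $D$.

If $u_\infty=\Lambda p_\infty$ in $D$, then the $C^1$ function $u_\infty$ attains its minimum at every point of $\partial D$, and so $\nabla u_\infty=0$ there. This contradicts Hopf's lemma at a point where a ball in $D$ touches $\partial D$. Hence $u_\infty>\Lambda p_\infty$ in $D$, and $(u_j-\Lambda p_j)(e_n/2)\ge c_1>0$ for large $j$.

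Fix $\eps>0$. For large $j$, the function $H=u_j-(\Lambda-\eps)p_j$ is nonnegative and harmonic in $D_j\cap B_1$, and $H(e_n/2)\ge c_1$. By (A2), $H\ge c_2p_j$ near the origin, with $c_2>0$ independent of $\eps$ and $j$. For $\eps<c_2$ this contradicts the definition of $\Lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(3)}
Let $L_*=(n-1)^{-1/2}\geq L$ and $x_0\in\partial\Omega_0$. We show that the conclusion of Lemma~\ref{lem:waiting}(3) fails at $x_0$. After a rotation and a dilation, $x_0=e_n$. Write $x=(y,1-z)$ with $y\in\R^{n-1}$. The domain $\Omega_0$ contains $\{\log|x|<-L_*\dist(x/|x|,e_n)\}$. Near $x_0$ it therefore contains
\[
\{z>L_*|y|+C(z^2+|y|^2)\}.
\]
Fix $K>2nC$. The polynomials $Q=z^2-L_*^2|y|^2$ and $H=(1+3Kz)Q-2Kz^3$ are harmonic. Let $U=\{0<z<z_1,\ H>0\}$, with $z_1\le1/(3K)$ small.

On $\overline U\setminus\{x_0\}$ we have $Q\ge Kz^3>0$. Hence $z^2+|y|^2\le nz^2$ and $z-L_*|y|\ge Kz^2/2$ there, and so $\overline U\setminus\{x_0\}\subset\Omega_0$. The maximum principle gives $p^0\ge cH$ in $U$. In particular $p^0\ge cz^2$ on the axis $y=0$. \qed

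\subsection{Proof of Theorem~\ref{thm:main}(4) and (5)}
Apply Section~\ref{sec:green} to $\eta_0$. By Lemma~\ref{lem:waiting}(1), $W(t)\subset E_{A,\rho}$ with $A=C_n/t$ and $\rho=r_0/2$. Proposition~\ref{prop:count} gives both bounds on the Minkowski dimension, since $d(L)=2-m$.

Let $n=2$ and $L>1$, and now let $A,\rho>0$ be arbitrary. By \eqref{eq:count_2}, for small $\lambda$ the set $E_{A,\rho}$ is covered by $CA^{m-1}\lambda^{m-2}$ arcs of length $\lambda$. So $\cH^{d(L)}(E_{A,\rho})\le CA^{m-1}$. The sets $E_{A,\rho}$ increase as $\rho\downarrow0$, and their union contains $W(t)$ by Lemma~\ref{lem:waiting}(3). Thus $\cH^{d(L)}(W(t))\le CA^{m-1}$, and we let $A\to0$. \qed

\section{Interfaces with Large Singular Sets}\label{sec:examples}
We prove Theorem~\ref{thm:sharp}. By Lemma~\ref{lem:waiting}(2), it is enough to find $\eta_0$ and $T$ such that $W(T)$ contains a nonempty compact set of the stated dimension.

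\subsection{A sufficient condition for waiting}
\begin{lemma}[Cutoff barrier]\label{lem:barrier}
Let $\eta_1$ and $b\ge0$ be Lipschitz functions on $\Sp$, and let $\eta_0=\eta_1-b$. Suppose that $E=\{b=0\}$ is nonempty, and put $\widehat E=\{e^{\eta_1(\omega)}\omega:\omega\in E\}$. Suppose that the pressure $p_1$ of $\Omega_1=\Omega_{\eta_1}$ satisfies
\[
p_1\le C\dist(\cdot,\widehat E)^2\ \text{ near }\widehat E,\qquad p_1(r\omega)\le Cb(\omega)^2\ \text{ for }r\omega\in\Omega_1\setminus\Omega_0 .
\]
Then the solution with datum $\eta_0$ has $E\subset W(T)$ for some $T>0$.
\end{lemma}

\begin{proof}
The closed sets $F_0=\overline{\Omega_0}$ and $F_1=\R^n\setminus\Omega_1$ meet exactly in $\widehat E$. Let $\rho_i\simeq\dist(\cdot,F_i)$ be regularized distances, smooth off $F_i$, with $|\nabla^j\rho_i|\le C_j\rho_i^{1-j}$ \cite[Chapter~VI]{Stein}. Let $\zeta$ be smooth, with $0\le\zeta\le1$, $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty]$. Then $\chi=\zeta(\rho_1/\rho_0)$ is smooth off $\widehat E$. It equals $1$ near $F_0\setminus\widehat E$ and $0$ near $F_1\setminus\widehat E$.

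Where $\chi$ is not locally constant, we are in $\Omega_1\setminus\Omega_0$ and $\rho_0\simeq\rho_1$. Since $\eta_0$ and $\eta_1$ are Lipschitz, $b\le C(\rho_0+\rho_1)$ there. So $p_1\le C\rho_1^2$ at such points, and $|\nabla p_1|\le Cp_1/\rho_1\le C\rho_1$. It follows that $|\Delta(\chi p_1)|\le M$ there, for some constant $M>0$.

Put $T=1/M$ and $v=T\chi p_1$, with $v=0$ on $\widehat E$. Then $v-T\cN$ is continuous, and $\Delta(v-T\cN)\le1-\one_{\Omega_0}$ off $\widehat E$. The inequality extends across $\widehat E$. To see this, multiply a test function by a cutoff which vanishes within $\eps$ of $\widehat E$ and equals $1$ beyond distance $3\eps$. Since $v\le C\dist(\cdot,\widehat E)^2$, the error is at most $C|\{\eps\le\dist(\cdot,\widehat E)\le3\eps\}|$, which tends to zero. Lemma~\ref{lem:comparison} now gives $u^T\le v$, so $u^T=0$ on $\widehat E$.
\end{proof}

\subsection{The planar case}
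\begin{lemma}[Model domains]\label{lem:model}
For $\ell>1$ there are an $\ell$-Lipschitz function $g:\R\to\R$ with $g(0)=0$, a compact set $E\subset[-1,1]$ with $\dim E\ge d(\ell)$, and a positive harmonic function $P$ on $\{y>g(\alpha)\}$, such that
\[
P(X)\le C\,|X-(\alpha,g(\alpha))|^2\qquad\text{for all }\alpha\in E\text{ and all }X\text{ in this domain}.
\]
\end{lemma}

\begin{proof}
Let $a=\frac2\pi\arctan\ell\in(\frac12,1)$. Take a self-similar Cantor set $K\subset[0,1]$ of dimension $1-\frac1{2a}$. Its natural probability measure satisfies $\mu([\xi-r,\xi+r])\ge cr^{1-1/(2a)}$ for $\xi\in K$ and $r\le1$. In the upper half-plane define $F$ and a primitive $f$ by
\[
F(\zeta)=1+\int\frac{i\,d\mu(\xi)}{\zeta-\xi},\qquad f'=F^a .
\]
Since $\re F\ge1$, we have $|\arg f'|\le\arctan\ell$ and $\re f'\ge c|F|^a\ge c$. Also $|f'|\le(1+1/\im\zeta)^a$, so $f$ is continuous up to $\R$. We normalize $f(0)=0$.

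Integration along segments gives $|f(\zeta)-f(\zeta')|\ge c|\zeta-\zeta'|$, and shows that $f(\R)$ is the graph of an $\ell$-Lipschitz function $g$ on $\R$. Thus $f$ is proper and injective on the closed half-plane, and maps the open half-plane onto one side of this graph. It is the upper side because $f'\to1$ at infinity.

For $\xi\in K$ and $r\le1$ we have $\re F(\xi+ir)\ge cr^{-1/(2a)}$. Hence
\[
|f(\xi+ir)-f(\xi)|\ge\int_0^r\re f'(\xi+is)\,ds\ge c\,r^{1/2}.
\]
Let $S(\alpha,y)=(\alpha,y+g(\alpha))$, a bi-Lipschitz map of the plane. Then $S^{-1}\circ f$ is a quasiconformal self-map of the half-plane. By reflection it extends to a quasiconformal map of the plane, and therefore so does $f$. Using (A5) when $|\zeta-\xi|\le1$, and the linear lower bound otherwise, we obtain
\[
|\zeta-\xi|\le C\,|f(\zeta)-f(\xi)|^2\qquad\text{for }\xi\in K,\ \im\zeta\ge0 .
\]
This gives the required bound for $P=\im f^{-1}$ and $E=\re f(K)$. With $\zeta\in K$ it also gives $\dim E=\dim f(K)\ge2\dim K=d(\ell)$. A dilation puts $E$ inside $[-1,1]$.
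\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp} for $n=2$]
We place small copies of the models along one side of an acute corner. Use the coordinates $X=(\alpha,y)$, $x=e^{-y+i\alpha}$, $|\alpha|\le\pi$, which preserve harmonicity. The domain $\Omega_1\setminus\{0\}$ will be $\{y>\phi(\alpha)\}$, where $\phi=-\eta_1$.

\emph{Step 1: the domain.} Fix $\ell\in(1,L)$, and $\tau\in(0,\frac18)$ such that $\ell_\pm:=\ell\pm16L\tau$ lie in $(1,L)$. Take $\ell_j\in(1,L)$ with $\ell_j\to L$. Let $g_j,E_j,P_j$ be given by Lemma~\ref{lem:model} for $\ell_j$. Let $s_j>0$ be small numbers, to be chosen, with $s_{j+1}\le s_j/4$. Set
\[
\phi(\alpha)=\ell s_j+\tau s_j\,g_j\Bigl(\frac{\alpha-s_j}{\tau s_j}\Bigr)\qquad\text{on }I_j:=\{|\alpha-s_j|\le2\tau s_j\}.
\]
Set $\phi=\ell|\alpha|$ outside $\bigcup_j(s_j/2,3s_j/2)$, and interpolate linearly in between. On $I_j$ we have $|\phi-\ell\alpha|\le4L\tau s_j$. It follows that
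\[
\phi\ge\ell_-|\alpha|,\qquad|\phi'|\le\ell_j\ \text{ on }I_j,\qquad|\phi'|\le\ell_+\ \text{ elsewhere}.
\]
The set $E=\{0\}\cup\bigcup_j(s_j+\tau s_jE_j)$ is compact, and $\dim E\ge\sup_jd(\ell_j)=d(L)$. We take $s_1$ so small that $\widehat E\subset\{|X|\le\frac12\}$.

\emph{Step 2: the pressure.} The domain $\{y>\ell_-|\alpha|\}$ contains $\{y>\phi\}$ and has an acute corner at $X=0$. Comparison with its pressure gives
\begin{equation}\label{eq:corner}
p_1(X)\le C|X|^\gamma\qquad\text{for }|X|\le1,
\end{equation}
where $\gamma>2$ and $C$ do not depend on the sequence $(s_j)$.

Let $X_0\in\widehat E$ lie over $I_j$. In the disc of radius $\tau s_j$ about $X_0$, our domain is a scaled copy of the $j$-th model. Apply (A2) to $p_1$ and the scaled copy of $P_j$. With \eqref{eq:corner} this gives
\begin{equation}\label{eq:piece}
p_1(X)\le C_j\,s_j^{\gamma-2}|X-X_0|^2\qquad\text{for }|X-X_0|\le c\tau s_j .
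\end{equation}
Here $c$ depends only on $L$. The constant $C_j$ depends on the $j$-th model, but not on $X_0$ or on the sequence of scales. Fix $\beta\in(0,1)$ with $2\beta<\gamma-2$, and choose the $s_j$ so small that
\[
C_j\,s_j^{\gamma-2-2\beta}\le1,\qquad4s_j^\beta\le L-\ell_j .
\]
We claim that
\begin{equation}\label{eq:global}
p_1(X)\le C|X|^{2\beta}\dist(X,\widehat E)^2\qquad\text{for }|X|\le1 .
\end{equation}
Let $X_0$ be a point of $\widehat E$ nearest to $X$. If $X_0$ lies over $I_j$ and $|X-X_0|\le c\tau s_j$, then $|X|\simeq s_j$ and \eqref{eq:piece} applies. In all other cases $|X|\le C|X-X_0|$, and \eqref{eq:corner} applies.

\emph{Step 3: the datum.} Put $b(\alpha)=\eps|\alpha|^\beta\dist(\alpha,E)$, where $0<\eps\le1$ and $2\pi\eps\le L-\ell_+$. Then $|b'|\le2\eps|\alpha|^\beta$. This is at most $L-\ell_j$ on $I_j$, and at most $L-\ell_+$ everywhere. So $\eta_0=\eta_1-b$ is $L$-Lipschitz.

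In $\Omega_1\setminus\Omega_0$ we have $|X|\le C|\alpha|$ and $\dist(X,\widehat E)\le C\dist(\alpha,E)$. On the part of this set where $|X|\le1$, \eqref{eq:global} gives $p_1\le Cb^2$. On the rest, $b$ is bounded below and $p_1$ is bounded. Lemma~\ref{lem:barrier} gives $E\subset W(T)$ for some $T>0$. Finally $\dim E=d(L)$, by Theorem~\ref{thm:main}(4).
\end{proof}

\subsection{Higher dimensions}
\begin{lemma}\label{lem:plant}
Let $0<\ell<L$ and $z_0>0$, and let $K\subset\R^{n-1}$ be nonempty and compact. Suppose that on
\[
D=\{(y,z)\in\R^{n-1}\times\R:\ \ell\dist(y,K)<z<z_0\}
\]
there is a superharmonic function $P\in C(\overline D)$ with $P\simeq z^2$. Then for some $L$-Lipschitz $\eta_0$ and some $T>0$, the set $W(T)$ contains a bi-Lipschitz copy of $K$.
\end{lemma}

\begin{proof}
We may assume $0\in K$. Fix $\ell'\in(\ell,L)$. The normals of the surface $x_n=1-\ell\dist(x',\eps K)$ make an angle at most $\arctan\ell$ with $e_n$. In a neighborhood of the point $e_n$ that does not depend on $\eps$, they make an angle at most $\arctan\ell'$ with $x$. There the surface is the radial graph of $e^{\eta_1}$ over a spherical cap, with $\eta_1$ an $\ell'$-Lipschitz function. Extend $\eta_1$ to $\Sp$ with the same constant.

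For small $\eps$, the map $(y,z)\mapsto(\eps y,1-\eps z)$ takes $\overline D$ into this neighborhood. The pressure $p_1$ vanishes on the image of $\partial D\cap\{z<z_0\}$, so $p_1\le CP$ on the image of $D$ by the maximum principle. Hence $p_1\le C\dist(\cdot,\widehat E)^2$ near $\widehat E=\eps K\times\{1\}$.

Let $E$ be the radial projection of $\widehat E$, and put $b=(L-\ell')\dist(\cdot,E)$. In $\Omega_1\setminus\Omega_0$ the pressure $p_1$ is bounded and $\dist(\cdot,\widehat E)\le Cb$. So Lemma~\ref{lem:barrier} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp} for $n\ge3$]
\emph{Step 1: bounded slopes.} Let $k=\lfloor L^{-2}\rfloor+1$, so that $k\le n-1$, and choose $\ell\in(k^{-1/2},L)$. Lemma~\ref{lem:plant} applies with
\[
K=\{0\}^k\times[0,1]^{n-1-k},\qquad P=z^2-(y_1^2+\dots+y_k^2)/k .
\]
The codimension of $K$ is $k\le(1+L^2)L^{-2}$. This proves the theorem for $L$ below any fixed absolute constant.

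From now on $L$ is large and $\ell=L/2$. It suffices to construct $K\subset\R^k$ and $P$ for $k=n-1\in\{2,3\}$. For $n\ge5$ we then use the product of the three-dimensional set with $[0,1]^{n-4}$, and the same $P$.

\emph{Step 2: the set.} Let $\sigma=2^{-N}$, where $N\ge2$ will be chosen. Let $K\subset[0,1]^k$ be the attractor of the maps
\[
y\mapsto2^{-i}(y+e),\qquad1\le i\le N,\quad e\in\{0,1\}^k\setminus\{0\}.
\]
They send the open unit cube to disjoint subcubes. By the Moran--Hutchinson formula \cite{Hut}, $\dim K=k-\kappa$, where $\kappa\geq0$ and
\[
1=\sum_{i=1}^N(2^k-1)\,2^{-i(k-\kappa)}\ge2^\kappa(1-\sigma^k).
\]
Thus $\kappa\le2\sigma^k$. Each $y\in K$ has a binary expansion, with digits in $\{0,1\}^k$, in which no $N$ consecutive digits are zero. Therefore
\begin{equation}\label{eq:holes}
2^jy\notin(0,\sigma)^k+\Z^k\qquad\text{for }y\in K,\ j\ge0 .
\end{equation}

\emph{Step 3: the correctors.} Let $\varrho$ be smooth and $\Z^k$-periodic, with mean one, supported in $[\sigma/4,3\sigma/4]^k+\Z^k$, and with $0\le\varrho\le C\sigma^{-k}$. Let $\phi$ be the periodic solution of $\Delta\phi=4(\varrho-1)$ with mean zero. Convolution with the periodic Green function gives
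\[
\|\phi\|_{L^\infty}\le M:=\begin{cases}C\log(1/\sigma)&\text{if }k=2,\\ C/\sigma&\text{if }k=3.\end{cases}
\]
Put $\phi_j(y)=4^{-j}\phi(2^jy)$ for $j\ge0$. By \eqref{eq:holes}, $\Delta\phi_j=-4$ wherever $\dist(y,K)<2^{-j}\sigma/4$.

\emph{Step 4: the barrier.} Fix $\psi\in C_c^\infty((\frac12,2))$ with $\psi\ge0$ and $\sum_{j\in\Z}\psi(2^jz)=1$ for $z>0$. Let $z_j=2^{-j}\ell\sigma/16$, and on the set $D$ of Lemma~\ref{lem:plant} define
\[
P(y,z)=z^2+\sum_{j\ge0}\psi(z/z_j)\,\phi_j(y).
\]
For $0<z\le z_0$ the coefficients $\psi(z/z_j)$ sum to one, and at most two of them are nonzero. If the $j$-th is nonzero at a point of $D$, then $\dist(y,K)<2z_j/\ell=2^{-j}\sigma/8$, so $\Delta\phi_j=-4$ there. Moreover $|\phi_j|\le256\,\eps z_j^2$, where $\eps:=M/(\ell\sigma)^2$. Hence, in $D$,
\[
|P-z^2|\le C\eps z^2,\qquad\Delta P\le2-4+C\eps .
\]
Lemma~\ref{lem:plant} applies once $\eps$ is below a small absolute constant. For large $L$ this is achieved by a dyadic $\sigma\le\frac14$ with $\sigma^2\simeq L^{-2}\log L$ if $k=2$, and with $\sigma^3\simeq L^{-2}$ if $k=3$. Since $\kappa\le2\sigma^k$, the theorem follows.
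\end{proof}

\appendix
\section{Classical Results}\label{app}

\textbf{(A1) Harmonic measure} \cite{Dah}. The harmonic measure of a bounded Lipschitz domain has an $L^2$ density with respect to surface measure, with a bound depending only on the Lipschitz character and the position of the pole. In our notation, $\|\cP[\eta]\|_{L^2}$ is bounded in terms of $n$ and $\|\eta\|_{W^{1,\infty}}$.

\textbf{(A2) Boundary Harnack inequality} \cite[Chapter~11]{CS}. Let $D$ be the epigraph of an $M$-Lipschitz function, with $0\in\partial D$. Let $P,H\ge0$ be harmonic in $D\cap B_1$, and let $P$ vanish continuously on $\partial D\cap B_1$. Then, for some $c=c(n,M)\in(0,\frac12)$,
\[
c\,H(e_n/2)\,P\le P(e_n/2)\,H\qquad\text{in }D\cap B_c .
\]
The usual statement assumes that $H$ also vanishes on $\partial D$. The form above follows by bounding $H$ from below, away from $e_n/2$, by a multiple of the Green function with pole $e_n/2$.

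\textbf{(A3) The obstacle problem} \cite{Gus,GS}. Let $D\ni0$ be a bounded domain and $t>0$. There is a compactly supported $u\ge0$, positive in $D$, such that $u-t\cN\in W^{2,q}_{\rm loc}(\R^n)$ for all $q<\infty$ and $\Delta u=\one_{\{u>0\}}-\one_D-|\Sp|t\delta$.

\textbf{(A4) Regular free boundary points} \cite{Caf77,Caf98,KN}. Let $u\ge0$ solve $\Delta u=\one_{\{u>0\}}$ in $B_\rho(x_0)$, with $x_0\in\partial\{u>0\}$. Suppose that $|\{u=0\}\cap B_r(x_0)|\ge cr^n$ for all $r\le\rho$. Then the free boundary is a $C^{1,\gamma}$ graph in a ball about $x_0$. The radius of the ball, the exponent and the norm depend only on $n,\rho,c$. This graph is real analytic, and $u$ is $C^2$ up to it from the positive side.

\textbf{(A5) Quasisymmetry} \cite[Chapter~3]{AIM}. If $f$ is a quasiconformal homeomorphism of the plane, there is $C$ such that $|f(\zeta')-f(\xi)|\le C|f(\zeta)-f(\xi)|$ whenever $|\zeta'-\xi|\le|\zeta-\xi|$.

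\end{document}
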